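\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\Np}{\mathrm{N}\mathfrak{p}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}

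\title[Splitting of primes and small points]{Green functions and the splitting of primes in fields generated by small points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11R45, 11G50, 11R06, 37P30}

\begin{abstract}
The known Brun--Titchmarsh inequalities for the Chebotarev density theorem require the primes to range up to a power of a discriminant, which is in general exponentially large in the degree. We prove an unconditional inequality which is valid as soon as the range exceeds the degree. For a squarefree integral polynomial of degree $n$ and Mahler measure $M$, and for every $x\geq n$, the completely split primes $p\leq x$ satisfy $\sum\log p\ll x\log(nM)/n$. No assumption is made on the Galois group. The result follows from an inequality for adelic Green functions on the projective line, which also covers the dynatomic and iterated preimage fields of every rational map. As a further application we show that a rational map has $O(D^2\log D)$ preperiodic points of degree at most $D$.
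\end{abstract}

\maketitle

\section{Introduction}

Let $g=a\prod_{i=1}^n(t-\alpha_i)\in\Z[t]$ be a primitive polynomial of degree $n\geq 2$ without multiple roots. Its Mahler measure is
\[
M(g)=|a|\prod_{i=1}^n\max(1,|\alpha_i|),
\]
see e.g.~\cite[Chapter 1]{BG}. The function $\log^+|z|$, which appears on taking logarithms, is the Green function of the unit disc, and $\frac1n\log M(g)$ is the mean Weil height of the roots. The Mahler measure is at most the Euclidean norm of the vector of coefficients. Hence $\log M(g)=O(\log n)$ if the coefficients are bounded by a power of $n$. Its basic connection with the reductions of $g$ is Mahler's inequality \cite{Ma}
\begin{equation}\label{eq:mahler}
|\disc(g)|\leq n^nM(g)^{2n-2}.
\end{equation}

\subsection{The Brun--Titchmarsh problem}

Write $N_p(g)$ for the number of distinct roots of $g$ in $\F_p$. For $g=t^n-1$ we have $N_p(g)=n$ exactly when $p\equiv 1\pmod n$. The Brun--Titchmarsh inequality \cite{MV} bounds the number of these primes up to $x$ by $2x/(\varphi(n)\log(x/n))$. Its usefulness lies in the fact that it holds for all $x>n$. The lack of such a bound for non-abelian fields is a familiar obstacle whenever the Chebotarev density theorem has to be summed over a family of fields, see for instance the discussion by Kowalski \cite{Ko}.

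\begin{problem}\label{prob}
Without any hypothesis on the Galois group of $g$, bound the number of primes $p\leq x$ with $N_p(g)=n$, saving a power of $n$, when $x$ is only a power of $n$.
\end{problem}

Some restriction on the size of $g$ is necessary. By the Chinese remainder theorem there are irreducible polynomials of degree $n$ which split modulo all primes between $n$ and $x$.

Lagarias, Montgomery, and Odlyzko proved an upper bound of the expected order in the Chebotarev density theorem when $\log x$ is somewhat larger than the logarithm of the discriminant \cite{LMO}. Thorner and Zaman \cite{TZ} and Debaene \cite{De} extended the range by sieving in a subfield over which the extension is abelian. They still need $x$ to exceed a power of the discriminant of this subfield, and so $x$ is exponentially large in its degree. The recent bounds of Banks \cite{Ban} also concern primes up to a power of the discriminant. At the other extreme, a split prime which is much smaller than $n$ divides $\disc(g)$ to a high power, and \eqref{eq:mahler} limits the number of such primes. This is the argument of Bombieri and Zannier \cite{BZ}. It gives nothing for $p>n$.

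In the present paper we solve Problem~\ref{prob} for all polynomials with $\log M(g)\leq n^{1-\varepsilon}$, in the whole range $x\geq n$. We also treat primes modulo which only some of the roots are rational.

\begin{theorem}\label{thm:poly}
Let $g\in\Z[t]$ be primitive of degree $n\geq2$ without multiple roots. For all $x\geq n$ and $1\leq R\leq n$ we have
\[
\sum_{\substack{p\leq x\\ N_p(g)\geq R}}\log p\ll x\left(\frac{n\log M(g)}{R^2}+\frac{n^2\log n}{R^3}\right)
\]
with an absolute implied constant. In particular,
\begin{equation}\label{eq:split}
\sum_{\substack{p\leq x\\ N_p(g)=n}}\log p\ll \frac{x\log (nM(g))}{n}.
\end{equation}
\end{theorem}

\begin{remark}
The polynomial $t^n-1$ shows that \eqref{eq:split} cannot be improved by more than a factor $\log n$ when $\log M(g)=O(\log n)$. We have not been able to remove this factor. Under the generalized Riemann hypothesis, the usual error term for the sum in \eqref{eq:split} is larger than $\sqrt x\log x$, see \cite{Se}. Hence for such polynomials and $x\leq n^{2-\varepsilon}$ our bound is stronger than the one given by the conditional Chebotarev theorem.
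\end{remark}

\begin{corollary}\label{cor:typical}
Assume that $M(g)\leq n^A$. For all $x\geq n$ and $\lambda\geq1$, the primes $p\leq x$ with $N_p(g)\geq\lambda\, n^{2/3}(\log n)^{1/3}$ satisfy $\sum\log p\ll(1+A)\,x/\lambda^3$.
\end{corollary}

Our approach is to place the roots in the plane. If $\alpha$ is rational modulo $p$, then the point $(\alpha,\alpha)$ lies modulo $p$ on the graph $y=t^p$ of the Frobenius map. Since $(\alpha+u)^p\equiv\alpha^p+u^p$, the horizontal line through this point agrees with the graph to order $p$. This line does not depend on $p$. We form an interpolation determinant from horizontal derivatives at the points $(\alpha,\alpha)$. A Wronskian argument shows that it is not zero, and it is divisible by a large power of every prime that we wish to count. Its Laplace expansion consists of derivatives of Vandermonde determinants, so that its size is controlled by averages of a Green function.

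The ingredients have well known sources. Frobenius congruences were combined with heights by Dobrowolski \cite{Do} and by Amoroso and Dvornicich \cite{AD}. The vanishing of the derivatives of $t^p$ is the basis of Stepanov's method \cite{St}. Interpolation determinants are due to Laurent, see \cite{La}, and the use of Wronskians goes back to Thue and Siegel.

\subsection{Dynatomic and iterated preimage fields}

We shall work more generally with adelic Green functions over a number field $K$. The main examples come from a rational map $f\in K(t)$ of degree $d\geq2$. Let $f^m$ be its $m$-th iterate and $\hat h_f$ its canonical height. For a Galois extension $L/K$ and a conjugacy class $C\subset\Gal(L/K)$ we put
\[
\vartheta_C(x,L)=\sum_{\Np\leq x}\log\Np,
\]
where the sum runs over the primes $\frakp$ of $K$ which are unramified in $L$ and have Frobenius class $C$. For the trivial class we write $\vartheta_1(x,L)$. The following result is a special case of Theorem~\ref{thm:bt} in the main text.

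\begin{theorem}\label{thm:dyn}
Let $S\subset\bar K$ be a $\Gal(\bar K/K)$-stable set of $n\geq 1$ points, and let $\eta$ be the mean value of $\hat h_f$ on $S$. For every conjugacy class $C\subset\Gal(K(S)/K)$ and all $x\geq n$ we have
\[
\vartheta_C(x,K(S))\ll|C|\,x\left(\eta+\frac{\log 2n}{n}\right),
\]
where the implied constant depends only on $K$ and $f$.
\end{theorem}

\begin{corollary}\label{cor:dyn}
Let $K_m$ be the field generated over $K$ by the fixed points of $f^m$.
\begin{enumerate}
\item For $x\geq d^m$ we have $\vartheta_1(x,K_m)\ll xm/d^m$.
\item If $a\in K$ does not belong to a periodic cycle containing a critical point, then for $x\geq d^m$ we have $\vartheta_1(x,K(f^{-m}(a)))\ll x(m+\hat h_f(a))/d^m$.
\item There is a finite set $\calB$ of places such that for every $0\leq s<1$ we have
\[
\lim_{x\to\infty}\frac1x\sum_{\substack{\Np\leq x\\ \frakp\notin\calB}}\log\Np\sum_{\substack{m\geq1\\ \frakp\text{ splits completely in }K_m}}d^{sm}=\sum_{m\geq1}\frac{d^{sm}}{[K_m:K]}<\infty.
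\]
\end{enumerate}
\end{corollary}

The last assertion is a dynamical analogue of the Titchmarsh divisor problem.

\subsection{Small points of bounded degree}

The same method can be applied to all pairs of conjugate points instead of the points $(\alpha,\alpha)$. Then every unramified prime contributes, and we obtain a bound for the number of points.

\begin{theorem}\label{thm:count-intro}
There is a constant $c_0=c_0(K,f)>0$ such that for all $D\geq2$ the number of $\alpha\in\bar K$ with $[K(\alpha):K]\leq D$ and $\hat h_f(\alpha)\leq c_0/D^2$ is $O(D^2\log D)$. In particular, $f$ has $O(D^2\log D)$ preperiodic points of degree at most $D$.
\end{theorem}

The exponent $2$ in the count is optimal, as is shown by $f=t^2$. Baker proved that a \emph{single} field of degree $D$ contains $O(D\log D)$ preperiodic points \cite{Bak}. In Theorem~\ref{thm:count-intro} the field is allowed to vary.

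The same bound holds for the algebraic integers all of whose conjugates lie in a given compact connected set of capacity one, which is the borderline case of the theorem of Fekete and Szeg\H{o} \cite{FS}. In particular it holds for the postcritically finite parameters $c$ of the family $f_c=t^2+c$.

\begin{corollary}\label{cor:factors}
\begin{enumerate}
\item The fixed points of $f^m$ form $O(\sqrt{md^m})$ Galois orbits over $K$.
\item For every $a\in K$, the set $f^{-m}(a)$ consists of $O\big(d^{m/2}(m+\hat h_f(a))^{1/2}\big)$ Galois orbits over $K$.
\item The polynomial $f_c^m(0)\in\Z[c]$ has $O(\sqrt{m2^m})$ distinct irreducible factors.
\end{enumerate}
\end{corollary}

Much more is expected to be true. Jones and Levy conjecture that the number in (2) is bounded if $a$ is not periodic \cite{JL}, and the Gleason polynomials, into which $f_c^m(0)$ factors, are conjectured to be irreducible, see \cite{BFKP}. We do not prove these conjectures. For polynomial maps, Boxall, Jones, and Schmidt obtained a bound of order $d^{(3/4+\varepsilon)m}$ for the number of factors of $f^m(t)-f^m(a)$ \cite{BJS}. There the roots do not have small height, and neither result contains the other.

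The paper is organized as follows. In Section~\ref{sec:green} we introduce adelic Green functions and verify their properties for rational maps and compact sets. Section~\ref{sec:zero} contains the zero estimate, and in Section~\ref{sec:main} we prove the main inequality. From it we derive the bounds for primes in Section~\ref{sec:primes} and the bounds for points of bounded degree in Section~\ref{sec:count}. Section~\ref{sec:ex} gives some examples.

\section{Adelic Green functions}\label{sec:green}

Throughout, $K$ is a number field with algebraic closure $\bar K$. For a place $v$ of $K$ we let $\C_v$ be the completion of an algebraic closure of $K_v$. Its absolute value is normalized to extend the usual real or $p$-adic absolute value of $\Q$. We put $w_v=[K_v:\Q_v]/[K:\Q]$. If $v=\frakp$ is finite and $\varpi$ is a uniformizer of $K_\frakp$, then
\begin{equation}\label{eq:unif}
w_\frakp\log|\varpi|=-\frac{\log\Np}{[K:\Q]}.
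\end{equation}

Let $\phi$ be a function of the $K$-embedding $\iota:\bar K\to\C_v$ which only depends on the restriction of $\iota$ to a finite extension $L/K$. We write $\Av_v\phi$ for its mean value over the $[L:K]$ embeddings of $L$. This does not depend on the choice of $L$. The product formula reads
\begin{equation}\label{eq:product}
\sum_vw_v\Av_v\log|\iota\gamma|=0,\qquad\gamma\in\bar K^\times.
\end{equation}

\begin{definition}\label{def:green}
An \emph{adelic Green function} over $K$ is a family $G=(G_v)$ of functions $G_v:\C_v\to\R$ for which there are a finite set $\calB$ of places, containing the archimedean ones, and constants $c>0$, $0<\kappa\leq1$ with the following properties.
\begin{enumerate}
\item[(i)] We have $G_v(z)=\log^+|z|$ for $v\notin\calB$, and $\big|G_v(z)-\log^+|z|\big|\leq c$ for $v\in\calB$.
\item[(ii)] If $v\in\calB$ and $|z-z'|\leq1$, then $|G_v(z)-G_v(z')|\leq c|z-z'|^\kappa$.
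\item[(iii)] If $v\in\calB$ and $z_1,\dots,z_N\in\C_v$, then
\[
\sum_{i<j}\log|z_i-z_j|\leq(N-1)\sum_{i=1}^NG_v(z_i)+cN\log N.
\]
\item[(iv)] The height $h(\alpha)=\sum_vw_v\Av_vG_v(\iota\alpha)$ is non-negative on $\bar K$.
\end{enumerate}
\end{definition}

The height $h$ is invariant under $\Gal(\bar K/K)$. By (i) it differs from the Weil height by a bounded function.

\subsection{Rational maps}

\begin{proposition}\label{prop:map}
For every $f\in K(t)$ of degree $d\geq2$ there is an adelic Green function with height $\hat h_f$.
\end{proposition}

\begin{proof}
Let $F$ be a pair of binary forms of degree $d$ over $K$ which represents $f$, and let $\|\cdot\|$ be the maximum norm on $\C_v^2$. We put
\[
H_v(Z)=\lim_{m\to\infty}d^{-m}\log\|F^m(Z)\|,\qquad G_v(z)=H_v(z,1)-\frac{\log|\Res(F)|}{2d(d-1)}.
\]
The local decomposition of the canonical height \cite[Chapter 10]{BR} and the product formula give $h=\hat h_f\geq0$. For almost all $v$ we have $H_v=\log\|\cdot\|$ and $|\Res(F)|=1$. For every $v$,
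\[
H_v-\log\|\cdot\|=\sum_{m\geq0}d^{-m}\,u\circ f^m,\qquad\text{where }u=d^{-1}\log\|F\|-\log\|\cdot\|.
\]
Here $u$ is a bounded function on $\PP^1(\C_v)$, and both $u$ and $f$ are Lipschitz continuous for the chordal metric. Hence the sum is bounded and H\"older continuous, see also \cite{FRL}. This gives (i) and (ii).

The function $g_v(z,z')=-\log|z-z'|+G_v(z)+G_v(z')$ is the dynamical Green function of $f$ in two variables. By \cite[Theorem 1.1]{Bak} there is a constant $C_v$ such that
\[
\sum_{i\neq j}g_v(z_i,z_j)\geq-C_vN\log N
\]
for all $N\geq2$ and all distinct $z_1,\dots,z_N\in\C_v$. This is (iii).
\end{proof}

\subsection{Compact sets of capacity one}

Let $E\subset\C$ be a compact set of logarithmic capacity one. Let $g_E$ be the Green function of the unbounded component of $\C\setminus E$ with pole at infinity, extended by zero to $\C$. We assume that
\begin{equation}\label{eq:holder}
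g_E(z)\leq c\operatorname{dist}(z,E)^\kappa
\end{equation}
for some $c>0$ and $0<\kappa\leq1$. If $E$ is connected, this holds with $\kappa=1/2$ by the classical distortion theorems for univalent functions. We refer to \cite{Ra} for the potential theory used below.

\begin{proposition}\label{prop:set}
The functions $G_\infty=g_E$ and $G_p=\log^+|\cdot|$ form an adelic Green function over $\Q$. Its height vanishes at every algebraic integer all of whose conjugates lie in $E$.
\end{proposition}

\begin{proof}
Only (ii) and (iii) need an argument. For $u\in\C$, the function $g_E(z+u)-c|u|^\kappa$ is subharmonic in $z$, is at most $\log^+|z|+O(1)$, and is non-positive on $E$. Hence it is at most $g_E(z)$, which gives (ii).

By the Bernstein--Walsh inequality, applied in each variable, it suffices to prove (iii) for $z_1,\dots,z_N\in E$. Let $\nu$ be the mean of the uniform probability measures on the circles of radius $r$ around the $z_i$. It is supported on the set $\{g_E\leq cr^\kappa\}$, which has capacity $\exp(cr^\kappa)$. Using the subharmonicity of the logarithm we find
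\[
\sum_{i\neq j}\log|z_i-z_j|+N\log r\leq N^2\iint\log|z-z'|\,d\nu(z)\,d\nu(z')\leq cN^2r^\kappa.
\]
The choice $r=N^{-1/\kappa}$ gives (iii), with a larger constant.
\end{proof}

If $E$ is the unit disc, then $h$ is the Weil height.

\section{Wronskians and a zero estimate}\label{sec:zero}

By a \emph{configuration of type $(k,b)$} we mean a set
\[
\Sigma=\bigcup_{i=1}^kA_i\times B_i\subset\bar K\times\bar K,
\]
where $A_1,\dots,A_k$ are pairwise disjoint, $B_1,\dots,B_k$ are pairwise disjoint, and each of these sets has $b\geq 1$ elements. We write $\Lambda=kb^2$ for the cardinality of $\Sigma$. The case $b=1$ suffices for the bounds for primes.

\begin{lemma}\label{lem:wronski}
Let $V\subset\bar K[t]$ be a subspace of dimension $r$, and let $W$ be the Wronskian of a basis of $V$. If $V$ has a subspace of dimension $e$ whose elements vanish to order at least $T$ at $\alpha$, then $W$ vanishes to order at least $e(T-r+e)$ at $\alpha$.
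\end{lemma}

\begin{proof}
Let $a_0<\dots<a_{r-1}$ be the orders of vanishing at $\alpha$ of the non-zero elements of $V$. The order of $W$ is $\sum_j(a_j-j)$. The sequence $a_j-j$ is non-negative and non-decreasing. If $e\geq1$, then $a_{r-e}\geq T$, so each of the last $e$ terms is at least $T-r+e$.
\end{proof}

\begin{proposition}\label{prop:zero}
Let $\Sigma$ be a configuration of type $(k,b)$, and let $\delta=\ell b$ for an integer $1\leq\ell\leq k$. Let $N$ and $T$ be positive integers with
\[
T\geq\frac{\delta N}{\Lambda}+\delta-1.
\]
Let $P\in\bar K[t,y]$ with $\deg_tP<N$ and $\deg_yP<\delta$. If $P(t,\beta)$ vanishes to order at least $T$ at $t=\alpha$ for every $(\alpha,\beta)\in\Sigma$, then $P=0$.
\end{proposition}

\begin{proof}
Assume that $P=\sum_{j<\delta}P_j(t)y^j$ is not zero. Let $V$ be the span of the $P_j$ and let $r$ be its dimension, so that $1\leq r\leq\delta$. The Wronskian $W$ of a basis of $V$ is a non-zero polynomial of degree less than $rN$.

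Let $V_i\subset V$ be the span of the polynomials $P(t,\beta)$ with $\beta\in B_i$, and put $e_i=\dim V_i$. By Lagrange interpolation, the polynomials $P(t,\beta)$ for any $\delta$ distinct values of $\beta$ span $V$. Hence any $\ell$ of the spaces $V_i$ span $V$, and the sum of their dimensions is at least $r$. Averaging over all choices of $\ell$ indices, we obtain
\[
\sum_{i=1}^ke_i\geq\frac{kr}{\ell}.
\]
The elements of $V_i$ vanish to order at least $T$ at each of the $b$ points of $A_i$. By Lemma~\ref{lem:wronski}, the Wronskian vanishes to order at least $e_i(T-\delta+1)$ at these points. Since the $A_i$ are disjoint, it follows that
\[
\deg W\geq b\cdot\frac{kr}{\ell}\cdot\frac{\delta N}{\Lambda}=rN.
\]
This is a contradiction.
\end{proof}

\section{The main inequality}\label{sec:main}

From now on we fix an adelic Green function $G$ over $K$ with height $h$. All implied constants depend only on $K$ and $G$. We use Chebyshev's bound $\sum_{\Np\leq x}\log\Np\ll x$ without further comment.

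Let $\frakp$ be a prime of $K$ with norm $q$ and uniformizer $\varpi$. We call $(z,w)\in\C_\frakp^2$ a \emph{Frobenius pair} if
\begin{equation}\label{eq:frobpair}
|w-z^q|\leq|\varpi|\max(1,|z|)^q\max(1,|w|).
\end{equation}
If $z$ lies in an unramified extension of $K_\frakp$ and $w$ is its image under the Frobenius automorphism, then $(z,w)$ is a Frobenius pair. This is clear for $|z|\leq1$, and for $|z|>1$ it follows by considering $1/z$. In particular, $(z,z)$ is a Frobenius pair for every $z\in K_\frakp$.

Let $\Sigma$ be a configuration of type $(k,b)$. For an embedding $\iota:\bar K\to\C_\frakp$ we let $\theta(\iota)\in[0,1]$ be the proportion of $(\alpha,\beta)\in\Sigma$ for which $(\iota\alpha,\iota\beta)$ is a Frobenius pair. Moreover, we put
\[
h(\Sigma)=\frac1\Lambda\sum_{(\alpha,\beta)\in\Sigma}\big(h(\alpha)+h(\beta)\big),
\]
and we write $u_+=\max(u,0)$.

\begin{theorem}\label{thm:main}
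For every positive multiple $\delta$ of $b$ and every $x\geq\Lambda$ we have
\[
\sum_{\Np\leq x}\Av_\frakp\big((\delta\theta-3)_+\big)\log\Np\ll\delta^2x\left(h(\Sigma)+\frac{\delta\log2\Lambda}{\Lambda}\right).
\]
\end{theorem}

The left hand side is always $O(\delta x)$. If $\delta>kb$, then $\delta^2>\Lambda$ and there is nothing to prove. For the rest of this section we may therefore assume that $\delta\leq kb$. We may also assume that $x$ is an integer.

\subsection{The determinant}

We put
\[
N=\delta x,\qquad T=\left\lceil\frac{\delta N}{\Lambda}\right\rceil+\delta-1.
\]
Since $\delta\Lambda\leq N$, we have
\begin{equation}\label{eq:param}
\delta N\leq\Lambda T\leq\delta N+N,\qquad\delta\leq T\leq\frac{2\delta^2x}{\Lambda}.
\end{equation}
Consider the matrix whose rows are indexed by the triples $(\alpha,\beta,s)$ with $(\alpha,\beta)\in\Sigma$ and $0\leq s<T$, and whose columns are indexed by the monomials $t^iy^j$ with $0\leq i<N$ and $0\leq j<\delta$. Its entries are the Taylor coefficients
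\[
\binom is\alpha^{i-s}\beta^j
\]
of order $s$ of $t^i\beta^j$ at $t=\alpha$. By Proposition~\ref{prop:zero} the columns are linearly independent. Hence there is a set $\calR$ of $\delta N$ rows such that the corresponding determinant $\Delta\in\bar K$ is not zero. By \eqref{eq:param}, at most $N$ rows lie outside $\calR$.

For an embedding $\iota:\bar K\to\C_v$ we put
\[
\Phi(\iota)=\sum_{(\alpha,\beta,s)\in\calR}\Big((N-1)G_v(\iota\alpha)+(\delta-1)\log^+|\iota\beta|\Big).
\]
In the proofs of the next two lemmas we use $\iota$ to view $\bar K$ as a subfield of $\C_v$.

\subsection{Local estimates}

\begin{lemma}\label{lem:bad}
If $v\in\calB$, then $\log|\iota\Delta|\leq\Phi(\iota)+O(\delta NT\log2\Lambda)$.
\end{lemma}

\begin{proof}
Write the rows as $\rho=(\alpha_\rho,\beta_\rho,s_\rho)$. We group the columns according to the exponent $j$. The Laplace expansion gives
\begin{equation}\label{eq:laplace}
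\Delta=\sum_{(I_0,\dots,I_{\delta-1})}\pm\prod_{j=0}^{\delta-1}\Big(V(I_j)\prod_{\rho\in I_j}\beta_\rho^j\Big).
\end{equation}
Here the sum runs over the ordered partitions of $\calR$ into $\delta$ sets of cardinality $N$, and
\[
V(I)=\det\left(\binom i{s_\rho}\alpha_\rho^{i-s_\rho}\right)_{\rho\in I,\ 0\leq i<N}.
\]
Introduce independent variables $z_\rho$ for $\rho\in I$. Up to sign, $V(I)$ is the coefficient of $\prod_\rho(z_\rho-\alpha_\rho)^{s_\rho}$ in the Taylor expansion of the Vandermonde polynomial $\prod_{\rho<\rho'}(z_\rho-z_{\rho'})$.

We apply Cauchy's estimate, which also holds over the non-archimedean fields $\C_v$, on the polydisc $|z_\rho-\alpha_\rho|\leq\Lambda^{-1/\kappa}$. On this polydisc we have $G_v(z_\rho)\leq G_v(\alpha_\rho)+c/\Lambda$ by Definition~\ref{def:green} (ii). Hence property (iii) gives
\[
\log|V(I)|\leq(N-1)\sum_{\rho\in I}G_v(\alpha_\rho)+\frac{cN^2}{\Lambda}+cN\log N+\frac{NT}{\kappa}\log\Lambda.
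\]
By \eqref{eq:param} we have $N\leq\Lambda T$, and so $N/\Lambda\leq T$ and $\log N\leq T\log2\Lambda$. Thus the last three terms are $O(NT\log2\Lambda)$. The sum \eqref{eq:laplace} has at most $\delta^{\delta N}$ terms, and $\log\delta\leq T$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:good}
Let $\frakp\notin\calB$ be a prime of norm $q$ with uniformizer $\varpi$. Then $\log|\iota\Delta|\leq\Phi(\iota)$. If $T\leq q\leq x$, then
\[
\log|\iota\Delta|\leq\Phi(\iota)+N\,(\delta\theta(\iota)-3)_+\log|\varpi|.
\]
\end{lemma}

\begin{proof}
Write $\langle z\rangle=\max(1,|z|)$. Every entry in the row $(\alpha,\beta,s)$ has absolute value at most
\begin{equation}\label{eq:rowbound}
\langle\alpha\rangle^{N-1}\langle\beta\rangle^{\delta-1}.
\end{equation}
Since $G_\frakp=\log^+|\cdot|$, the first assertion follows from the ultrametric inequality.

Now let $T\leq q\leq x$. For $0\leq i<N-q$ and $0\leq j<\delta-1$ we replace the monomial $t^iy^{j+1}$ by
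\[
(y-t^q)\,t^iy^j.
\]
This change of basis is integral and unipotent with respect to the degree in $y$. It preserves $\Delta$ and the bound \eqref{eq:rowbound}. The number of columns which are not replaced is $N+q(\delta-1)\leq2N$.

Suppose that $(\alpha,\beta)$ is a Frobenius pair. Then the Taylor coefficients of $\beta-t^q$ at $t=\alpha$ of order less than $q$ have absolute value at most $|\varpi|\langle\alpha\rangle^q\langle\beta\rangle$. For the constant term this is \eqref{eq:frobpair}, and for the other terms it holds because $\binom qs\in\frakp$ for $0<s<q$. For $i$ and $j$ as above, all Taylor coefficients of $t^i\beta^j$ have absolute value at most $\langle\alpha\rangle^{N-1-q}\langle\beta\rangle^{\delta-2}$. As $T\leq q$, we conclude that in the rows $(\alpha,\beta,s)$ the entries of the replaced columns are bounded by $|\varpi|$ times \eqref{eq:rowbound}.

By \eqref{eq:param}, the number of rows in $\calR$ which belong to Frobenius pairs is at least
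\[
\theta(\iota)\Lambda T-N\geq(\delta\theta(\iota)-1)N.
\]
In any term of the Leibniz expansion of $\Delta$, at most $2N$ of these rows are matched with columns that were not replaced. Hence every term has at least $(\delta\theta(\iota)-3)N$ factors which satisfy the improved bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The Weil height is $h+O(1)$, and $h$ is non-negative. Using $\delta\leq N$ and \eqref{eq:param} we find
\[
\sum_vw_v\Av_v\Phi\leq NT\Lambda\,h(\Sigma)+O(\delta^2N)\ll\delta N\big(N h(\Sigma)+T\big).
\]
We insert Lemmas~\ref{lem:bad} and \ref{lem:good} into the product formula \eqref{eq:product} for $\Delta$. In view of \eqref{eq:unif} we obtain
\[
N\sum_{\substack{T\leq\Np\leq x\\ \frakp\notin\calB}}\Av_\frakp\big((\delta\theta-3)_+\big)\log\Np\ll\delta N\big(Nh(\Sigma)+T\log2\Lambda\big).
\]
The primes in $\calB$ and those of norm less than $T$ contribute $O(\delta T)$ to the sum in the theorem. Therefore this sum is
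\[
\ll\delta\big(Nh(\Sigma)+T\log2\Lambda\big).
\]
Since $N=\delta x$ and $T\leq2\delta^2x/\Lambda$, this is the claimed bound.
\end{proof}

\section{Upper bounds for primes}\label{sec:primes}

Let $S\subset\bar K$ be a $\Gal(\bar K/K)$-stable set of $n\geq1$ points, and put $\eta=\frac1n\sum_{\alpha\in S}h(\alpha)$. For a prime $\frakp$ we let $N_\frakp(S)$ be the number of $\alpha\in S$ with $\iota\alpha\in K_\frakp$. It does not depend on the embedding $\iota:\bar K\to\C_\frakp$.

\begin{theorem}\label{thm:bt}
Let $x\geq n$.
\begin{enumerate}
\item For $0<R\leq n$ we have
\[
\sum_{\substack{\Np\leq x\\ N_\frakp(S)\geq R}}\log\Np\ll x\left(\frac{n^2\eta}{R^2}+\frac{n^2\log2n}{R^3}\right).
\]
\item For every conjugacy class $C\subset\Gal(K(S)/K)$ we have
\[
\vartheta_C(x,K(S))\ll|C|\,x\left(\eta+\frac{\log2n}{n}\right).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) we take $\Sigma=\{(\alpha,\alpha):\alpha\in S\}$. This is a configuration of type $(n,1)$ with $h(\Sigma)=2\eta$. Let $\delta=\lceil4n/R\rceil\leq5n/R$. If $N_\frakp(S)\geq R$, then $\theta(\iota)\geq R/n$ for every embedding $\iota$ into $\C_\frakp$, and so $\delta\theta(\iota)-3\geq1$. The assertion follows from Theorem~\ref{thm:main}.

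For (2) we fix $\sigma\in C$ and take $\Sigma=\{(\alpha,\sigma\alpha):\alpha\in S\}$ and $\delta=4$. Let $\frakp$ be unramified with Frobenius class $C$. Every embedding $\iota:K(S)\to\C_\frakp$ determines a Frobenius element $\sigma_\iota\in C$, and all elements of $C$ occur equally often. If $\sigma_\iota=\sigma$, then $\theta(\iota)=1$. Hence $\Av_\frakp((4\theta-3)_+)\geq1/|C|$, and we apply Theorem~\ref{thm:main} again.
\end{proof}

Together with Proposition~\ref{prop:map}, the second assertion gives Theorem~\ref{thm:dyn}.

\subsection{Integral polynomials}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
We take $K=\Q$ and the Green function of the unit disc, so that all constants are absolute. If $S$ is the set of roots of $g$, then $\eta=\frac1n\log M(g)$.

Suppose that $N_p(g)\geq R$. Then $g$ has at least $R/2$ simple roots or at least $R/2$ multiple roots in $\F_p$. In the first case Hensel's lemma gives $N_p(S)\geq R/2$, and these primes are bounded by Theorem~\ref{thm:bt} (1).

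For the second case, recall that $\Res(g,g')$ is up to sign the determinant of the map $(u_1,u_2)\mapsto u_1g+u_2g'$, where $\deg u_1<n-1$ and $\deg u_2<n$. If $g$ has $j$ multiple roots in $\F_p$, then modulo $p$ the image of this map has codimension at least $j$. Hence $p^j$ divides $\Res(g,g')$. By \eqref{eq:mahler} we have $0<|\Res(g,g')|\leq n^nM(g)^{2n-1}$. So the primes in the second case satisfy
\[
\sum\log p\ll\frac{n\log n+n\log M(g)}{R}.
\]
Because $R\leq n\leq x$, this is within the asserted bound.
\end{proof}

If $M(g)\leq n^A$, the bound of Theorem~\ref{thm:poly} is $\ll(1+A)xn^2R^{-3}\log n$. Since $N_p(g)\leq n$ for all $p$, this proves Corollary~\ref{cor:typical}.

\subsection{Rational maps}

For the last part of Corollary~\ref{cor:dyn} we also have to exclude very small primes. This is done by the discriminant argument of \cite{BZ}.

\begin{lemma}\label{lem:small}
If $\eta=0$ and $\frakp\notin\calB$ splits completely in $K(S)$, then $n\ll\Np$.
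\end{lemma}

\begin{proof}
Put $q=\Np$. We may assume that $n\geq2(q+1)$. Under every embedding into $\C_\frakp$, the points $\alpha_1,\dots,\alpha_n$ of $S$ reduce to points of $\PP^1(\F_q)$. Hence at least
\[
\frac n2\left(\frac n{q+1}-1\right)\geq\frac{n^2}{4(q+1)}
\]
pairs have the same reduction. For these pairs we have $|\alpha_i-\alpha_j|\leq|\varpi|\max(1,|\alpha_i|)\max(1,|\alpha_j|)$. We apply the product formula to $\prod_{i<j}(\alpha_i-\alpha_j)$, using Definition~\ref{def:green} (iii) at the places in $\calB$. This gives $n^2q^{-1}\log q\ll n\log n$. Thus $n/q\ll1+\log(n/q)$, and $n/q$ is bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dyn}]
We use the Green function of Proposition~\ref{prop:map}. The first two assertions are trivial for bounded $m$.

The map $f^m$ has $d^m+1$ fixed points counted with multiplicity. The multiple ones are parabolic. There are only finitely many parabolic periodic points, and at each of them the multiplicity is bounded independently of $m$, see \cite{Mi}. Hence the number $n_m$ of distinct fixed points in $\bar K$ is $d^m+O(1)$. They have height zero, and (1) follows from Theorem~\ref{thm:dyn}, applied with $2x$ in place of $x$.

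Now let $a$ be as in (2) and $f^m(z)=a$. If a critical point occurred twice among $z,f(z),\dots,f^{m-1}(z)$, it would be periodic and its cycle would contain $a$. Therefore the local degree of $f^m$ at $z$ is at most the product of the local degrees of $f$ at its critical points. So $f^{-m}(a)$ has $\gg d^m$ and at most $d^m$ elements. They all have height $\hat h_f(a)/d^m$, and (2) follows from Theorem~\ref{thm:dyn}.

For (3), let $a_m(x)$ be $1/x$ times the sum of $\log\Np$ over the primes $\frakp\notin\calB$ of norm at most $x$ which split completely in $K_m$. By Lemma~\ref{lem:small} there is a constant $C_1\geq1$ such that $a_m(x)=0$ unless $d^m\leq C_1x$. Applying (1) with $C_1x$ in place of $x$, we obtain $a_m(x)\ll m/d^m$ for all $m$ and $x$. For fixed $m$, the Chebotarev density theorem gives $a_m(x)\to1/[K_m:K]$. The assertion follows by dominated convergence.
\end{proof}

\section{Points of bounded degree}\label{sec:count}

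We return to an arbitrary adelic Green function and write $\deg\alpha=[K(\alpha):K]$.

\begin{theorem}\label{thm:count}
There is a constant $c_0>0$ such that for every $D\geq1$ the points $\alpha\in\bar K$ with
\[
\deg\alpha\leq D,\qquad h(\alpha)\leq\frac{c_0}{(\deg\alpha)^2}
\]
form $O(D\log2D)$ Galois orbits. In particular, their number is $O(D^2\log2D)$.
\end{theorem}

\begin{proof}
Let $b$ be a positive integer. Suppose that we are given $k$ distinct Galois orbits, each with at least $b$ and at most $3b/2$ elements and of height at most $c_0/b^2$. In the $i$-th orbit we choose a subset $B_i$ with $b$ elements. Then $\Sigma=\bigcup_iB_i\times B_i$ is a configuration of type $(k,b)$ with $h(\Sigma)\leq2c_0/b^2$.

Let $\frakp$ be unramified in the field generated by the orbits, let $\iota$ be an embedding into $\C_\frakp$, and let $\sigma_\iota$ be the corresponding Frobenius element. Since $\sigma_\iota$ permutes each orbit, we have
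\[
|B_i\cap\sigma_\iota^{-1}B_i|\geq2b-\frac{3b}2=\frac b2.
\]
Hence $\theta(\iota)\geq1/(2b)$. For $\delta=8b$ we get $\delta\theta(\iota)-3\geq1$.

We apply Theorem~\ref{thm:main}, divide by $x$, and let $x$ tend to infinity. Only finitely many primes were excluded, so the prime ideal theorem gives
\[
1\leq C_2\left(c_0+\frac{b\log(2kb^2)}{k}\right),
\]
where $C_2$ depends only on $K$ and $G$. We choose $c_0=1/(2C_2)$. Then $k\leq2C_2b\log(2kb^2)$, and therefore $k\ll b\log2b$.

Now put $b_1=1$ and $b_{j+1}=\lfloor3b_j/2\rfloor+1$. The intervals $[b_j,3b_j/2]$ cover the positive integers, and $b_{j+1}>3b_j/2$. Summing the above bound over all $b_j\leq D$, we obtain the theorem.
\end{proof}

Theorem~\ref{thm:count-intro} follows by Proposition~\ref{prop:map}. Proposition~\ref{prop:set} gives the following result.

\begin{corollary}\label{cor:fekete}
Let $E\subset\C$ be a compact set of capacity one which is connected or, more generally, satisfies \eqref{eq:holder}. There are $O(D^2\log2D)$ algebraic integers of degree at most $D$ all of whose conjugates lie in $E$.
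\end{corollary}

\begin{corollary}\label{cor:orbits}
A $\Gal(\bar K/K)$-stable set of $n\geq 1$ points of mean height $\eta$ consists of $O\big(\sqrt{n(\log2n+n\eta)}\big)$ Galois orbits.
\end{corollary}

\begin{proof}
Put $D=\sqrt{n/(\log2n+n\eta)}$. If $D<1$, the assertion is trivial. Otherwise we divide the orbits into three classes. There are at most $n/D$ orbits with more than $D$ elements. Theorem~\ref{thm:count} accounts for $O(D\log2n)$ further orbits. On each of the remaining ones the sum of the heights is at least $c_0/D$, so that there are at most $n\eta D/c_0$ of them. By the choice of $D$, all three bounds are $O(n/D)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:factors}]
We apply Corollary~\ref{cor:orbits}, disregarding the point at infinity. In (1) we have $n\leq d^m+1$ and $\eta=0$. In (2) we have $n\leq d^m$ and $n\eta\leq\hat h_f(a)$. For (3) we let $E$ be the Mandelbrot set, which is connected and has capacity one \cite{DH}. The polynomial $f_c^m(0)$ is monic of degree $2^{m-1}$, and all its roots lie in $E$. Hence they have height zero.
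\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Example 1}

Let $g=t^n-t-1$. Its Galois group is the full symmetric group \cite{Os}, and $M(g)\leq\sqrt3$. The discriminant of $g$ has size about $n^n$. Theorem~\ref{thm:poly} gives
\[
\sum_{\substack{p\leq x\\ N_p(g)\geq n/2}}\log p\ll\frac{x\log n}{n}
\]
for all $x\geq n$. For instance, for every $B\geq1$ there are only $O(B)$ primes between $n$ and $Bn$ modulo which $g$ has at least $n/2$ roots, uniformly in $n$.

\subsection{Example 2}

For large $X$, let $g$ be the product of the cyclotomic polynomials of prime index $\ell$ with $X<\ell\leq2X$. Then $M(g)=1$ and $n\asymp X^2/\log X$. The primes $p$ which are congruent to $1$ modulo one of these $\ell$ have density $\gg1/\log n$, and they satisfy $N_p(g)\geq X-1\geq\sqrt n$.

Hence no power of $n$ can be saved in Theorem~\ref{thm:poly} for $R\leq\sqrt n$. When $\log M(g)=O(\log n)$, the theorem saves a power for $R\geq n^{2/3+\varepsilon}$. We do not know the true threshold between the exponents $1/2$ and $2/3$.

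\subsection{Example 3}

For $f=t^2$ over $\Q$, the roots of unity of order at most $D$ are preperiodic and have degree at most $D$. Their number is $\sum_{j\leq D}\varphi(j)\gg D^2$, and they form $\lfloor D\rfloor$ Galois orbits. Thus Theorem~\ref{thm:count} is optimal up to the factor $\log2D$, and for $\eta=0$ Corollary~\ref{cor:orbits} is optimal up to the factor $\sqrt{\log2n}$.

\end{document}
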